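\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\sf E}}
\renewcommand{\P}{{\sf P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cX}{{\cal X}}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill\rule{1ex}{1ex}\medskip}

\title{Points of prescribed local form on fractional and multifractional Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine all the local forms that occur on a single path of fractional Brownian motion on $\R^N$. Almost surely, a self-similar law is the limit of the averaged enlargements of the path about some point if and only if its relative entropy per unit scale is at most $N$, and the set of such points has Hausdorff dimension $N$ minus this entropy. We obtain corresponding formulae for multifractional Brownian motion, and for the points of a fractional Brownian path at which a given constraint holds at every small scale. In particular, fractional Brownian motion has points of increase if and only if its index exceeds $1/2$.
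\end{abstract}

\section{Introduction}

This paper identifies the local forms that are present on one sample path of fractional or multifractional Brownian motion, and finds the size of the set of points at which each of them appears.

Falconer and L\'evy V\'ehel \cite{FL} call a process $Y$ $h$-{\it localisable} at $u$ if the enlargements
\begin{equation}
y\mapsto \frac{Y(u+ry)-Y(u)}{r^h} \label{enl}
\end{equation}
converge in law as $r\to0$, and they construct processes for which the limit, the {\it local form}, is prescribed. Under general conditions a local form is self-similar and, for almost all $u$, has stationary increments, see \cite{Fa,SSH}. For fractional Brownian motion (fBm) and multifractional Brownian motion (mBm) it is an fBm at every $u$. Here, however, $u$ is fixed before the path is drawn. The conspicuous features of a path, such as peaks, records and unusually calm instants, lie at points chosen by the path itself, and convergence in law says nothing about them.

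To define the local form of one path at an arbitrary point we average over scales, as is done for measures in \cite{Ho,MP}. Choose $r\in[\rho,1]$ with $\log r$ uniform. If the resulting distribution of (\ref{enl}) converges as $\rho\to0$, we call its limit $\nu$ the {\it pathwise local form} at $u$. It is the law of an $h$-self-similar process. Which laws occur, and at how many points?

The answer depends on a single number. Let $\mu_h$ be the law of index-$h$ fBm from $\R^N$ to $\R^d$, and put
\begin{equation}
I_h(\nu)=\lim_{\rho\to0}\frac{\mbox{entropy of $\nu$ relative to $\mu_h$ on }\{\rho\le|y|\le1\}}{\log(1/\rho)}. \label{ent}
\end{equation}
We prove that almost surely, for all $\nu$ at once, $\nu$ is the pathwise local form at some point if and only if $I_h(\nu)\le N$, and that then
\begin{equation}
\dim\{u:\mbox{the pathwise local form at $u$ is }\nu\}=N-I_h(\nu). \label{main}
\end{equation}
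For mBm the law $\nu$ may be prescribed as a function of $u$.

Many exceptional points are defined by a condition that must hold at every small scale, which averages cannot enforce. Our second main result is that for fBm the same entropy governs these points too. Let $\Phi$ be any Lipschitz functional of the values of (\ref{enl}) on an annulus. The set where $\limsup_{r\to0}\Phi<\lambda$ has dimension
\begin{equation}
N-\inf\{I_h(\nu):\mbox{ess\,sup}_\nu\,\Phi<\lambda\}, \label{main2}
\end{equation}
whenever this is positive. As an application, real fBm has points of increase precisely when $h>1/2$. Thus the theorem of Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK}, that Brownian motion never increases, is the boundary case.

Exceptional points have usually been studied one type at a time. For Brownian motion the Markov property gives the dimensions of slow points \cite{Da,Pe} and cone points \cite{Ev}, and the shapes seen at fast points along sequences of scales are described in \cite{DM}. For fBm, record times are treated in \cite{BCSW}, the existence of slow points in \cite{EL}, and their dimension in \cite{KL}. M\"onch \cite{Mon} has recently obtained a limit law for the enlargements of rough fBm about its maximum. Formula (\ref{main}) is analogous to Bowen's formula for generic points \cite{Bo} and to the spectra of branching random walks \cite{AB}. As far as we know, (\ref{main}) and the general formula (\ref{main2}) are new even for Brownian motion, and points of increase of fBm have not been constructed before.

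Section 2 gives definitions and a bound on enlargements that is valid at all points. In Section 3 we show that distant scales are nearly independent, which leads to the entropy in Section 4. Section 5 contains the general estimates for points of prescribed local form, and these are applied to fBm and mBm in Section 6. Formula (\ref{main2}) needs a different construction, based on a decomposition of fBm into independent layers. This is developed in Section 7 and used in Section 8. Points of increase and other examples are in Section 9.

\section{Pathwise local forms}

Throughout, logarithms are to base $2$, $\dim$ is Hausdorff dimension, and $c,C$ are positive constants that may change from line to line. A {\it cube of level} $j$ is a closed dyadic cube in $\R^N$ of side $2^{-j}$.

Let $\Omega$ be the space of continuous $f:\R^N\to\R^d$ with $f(0)=0$, under locally uniform convergence. Let $\cal P$ be the space of probability measures on $\Omega$ under weak convergence, and write $\nu(F)=\int F\,d\nu$. A {\it test function} on $\Omega$ is a bounded Lipschitz function of finitely many values $f(y_i)$ with $y_i\ne0$. There is a countable family of test functions that separates the points of $\cal P$.

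For $0<h<1$ put $Z_sf(y)=2^{hs}f(2^{-s}y)$. Let $\cS_h$ be the set of $\nu\in\cal P$ invariant under every $Z_s$, that is the set of $h$-self-similar laws. A continuous function $f$ on $\R^N$ has {\it pathwise local form} $\nu$ at $t$, with index $h$, if
$$\frac1T\int_0^T\delta_{Z_s(f(t+\cdot)-f(t))}\,ds\to\nu\quad\mbox{in $\cal P$ as }T\to\infty .$$
Any limit point of these averages lies in $\cS_h$, since applying $Z_a$ changes them by $O(|a|/T)$ in total variation.

We realise fBm of all indices together as a random field
\begin{equation}
X(t,h)=\int_{\R^N}(e^{it\cdot\xi}-1)\,a(h,\xi/|\xi|)\,|\xi|^{-h-N/2}\,\widehat W(d\xi). \label{field}
\end{equation}
Here $\widehat W$ is the Fourier transform of $\R^d$-valued white noise, and $a$ is a smooth complex function with $a(h,-\omega)=\overline{a(h,\omega)}$. Its modulus depends only on $h$ and is chosen so that each coordinate of $X(t,h)$ has variance $|t|^{2h}$. Thus $X(\cdot,h)$ has law $\mu_h$. Up to normalisation this covers the harmonisable field of \cite{BJR} and the moving average field of \cite{FL,PL}. We take a version that is continuous together with its derivatives in $h$, and write
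$$X^h_{t,s}(y)=2^{hs}\big(X(t+2^{-s}y,h)-X(t,h)\big),\qquad L^h_{t,T}=\frac1T\int_0^T\delta_{X^h_{t,s}}\,ds .$$
The joint law of $(X^h_{t,s})_{0<h<1}$ does not depend on $t$ or $s$. We omit $h$ when it is fixed.

Fix $0<h_0<h_1<1$, let $\beta=h_0/2$, and define
$$\|f\|_*=\sup_{y\ne y'}\frac{|f(y)-f(y')|}{|y-y'|^\beta(1+|y|+|y'|)},\qquad
V(t,s)=\sup_{h_0\le h\le h_1}\big(\|X^h_{t,s}\|_*+\|\partial_hX^h_{t,s}\|_*\big).$$
By the theorems of Arzel\`a--Ascoli and Prokhorov, the set ${\cal P}_K=\{\nu:\int\|f\|_*\,d\nu\le K\}$ is compact.

\begin{lem}\label{size}
$(a)$ For each $\gamma>0$ there is $K$ such that, for all $t$ and $T>0$,
$$\P\Big(\int_0^TV(t,s)\,ds>KT\Big)\le2^{-\gamma T}.$$

$(b)$ There is a constant $K$ such that almost surely, for all $t\in\R^N$,
$$\limsup_{T\to\infty}\frac1T\int_0^TV(t,s)\,ds\le K.$$

$(c)$ If $F$ is a test function, $h,h'\in[h_0,h_1]$ and $2^s|t-t'|\le\sqrt N$, then
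$$|F(X^{h'}_{t',s})-F(X^h_{t,s})|\le C_FV(t,s)\big((2^s|t-t'|)^\beta+|h-h'|\big).$$
\end{lem}

\begin{pf}
(a) For $k\le2$ the Gaussian field $\partial_h^kX(\cdot,h)$ has stationary increments, and its variance at $y$ is at most $C|y|^{2h}(1+|\log|y||)^{2k}$. By the theorems of Kolmogorov and Fernique, its $\beta$-H\"older constant on a ball of fixed radius has Gaussian tails. A union bound over the integer lattice gives $\E\|\partial_h^kX(\cdot,h)\|_*\le C$, uniformly for $h\in[h_0,h_1]$. Integrating in $h$ we get $\E V(t,s)=\E V(0,0)<\infty$.

Each difference quotient appearing in $V(t,s)$ is an integral against $\widehat W$. Its kernel is bounded by $C|\xi|^{-N/2}m(2^{-s}|\xi|)$, where $m(x)=\min\{x,1/x\}^{\epsilon}$ for some $\epsilon>0$. Replace $\widehat W(d\xi)$ by $\varphi(\xi)d\xi$ with $\|\varphi\|_2\le1$. By the Cauchy--Schwarz inequality, $V(t,s)^2$ then becomes at most $C\int|\varphi(\xi)|^2m(2^{-s}|\xi|)\,d\xi$, and the integral of this over $s\in\R$ is at most $C$. Hence the seminorm $\int_0^TV(t,s)\,ds$ is at most $C\sqrt T$ on the Cameron--Martin unit ball. Its mean is $T\,\E V(0,0)$, so (a) follows from Gaussian concentration, see \cite{Bog}.

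(b), (c) With $v=2^s(t'-t)$ we have $X^h_{t',s}(y)=X^h_{t,s}(y+v)-X^h_{t,s}(v)$. This gives (c), and also $V(t',s)\le(1+2|v|)V(t,s)$. For (b), apply (a) with $\gamma=N+1$ and $T=n$ at the centres of the level $n$ cubes in $[-n,n]^N$, and use the Borel--Cantelli lemma.
\end{pf}

In particular, almost surely, for every $t$ and $h$ the measures $L^h_{t,T}$ stay in a compact set as $T\to\infty$.

\section{Decoupling of scales}

In this section and the next $h$ is fixed and $\kappa=\min\{h,1-h\}$. The following lemma replaces the Markov property. For related estimates on the line see \cite{NS}.

\begin{lem}\label{corr}
There is a constant $C_0$ such that, for all $r>0$ and integers $\ell\ge3$, the following holds. If $\eta$ is a linear combination of coordinates of the $X(y)$ with $|y|\le r$, and $\eta'$ of those with $|y|\ge2^\ell r$, then
$$|\E(\eta\eta')|\le C_0\,2^{-\kappa\ell}\|\eta\|_2\|\eta'\|_2 .$$
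\end{lem}

\begin{pf}
By scaling and independence of the coordinates we may take $r=1$ and $d=1$. Write $\eta=\int X\,d\sigma$ and $\eta'=\int X\,d\sigma'$, where $\sigma,\sigma'$ are finitely supported signed measures. Let $\varphi$ be smooth with support in $B(0,2)$ and let $R>0$. Fourier inversion, the Cauchy--Schwarz inequality and (\ref{field}) give
\begin{equation}
\Big|\int\big(\varphi(y/R)-\varphi(0)\big)\sigma(dy)\Big|\le CR^{-h}\|\varphi\|_{C^{N+1}}\|\eta\|_2, \label{dual}
\end{equation}
since $\int|\widehat\varphi(\xi)|^2|\xi|^{2h+N}d\xi\le C\|\varphi\|^2_{C^{N+1}}$. The same holds for $\sigma'$ and $\eta'$.

Let $\chi$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and let $\chi_0(y)=\chi(y)-\chi(2y)$. The covariance of fBm gives
$$2\E(\eta\eta')=\sigma'(\R^N)\int|x|^{2h}\sigma(dx)+\iint\big(|y|^{2h}-|y-x|^{2h}\big)\sigma(dx)\sigma'(dy).$$
Taking $\varphi=\chi$ and $R=2^{\ell-1}$ in (\ref{dual}) shows that $|\sigma'(\R^N)|\le C2^{-h\ell}\|\eta'\|_2$. Taking $\varphi(x)=|x|^{2h}\chi_0(x)$ and $R=2^i$ shows that
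$$\Big|\int|x|^{2h}\sigma(dx)\Big|\le C\sum_{i\le0}2^{2hi}2^{-hi}\|\eta\|_2\le C\|\eta\|_2 .$$
The double integral equals $\sum_{i\ge\ell}\iint k_i(x,2^{-i}y)\,\sigma(dx)\sigma'(dy)$, where
$$k_i(x,z)=2^{2hi}\chi(x)\chi_0(z)\big(|z|^{2h}-|z-2^{-i}x|^{2h}\big).$$
This function is smooth and vanishes when $x=0$ or $z=0$. It is $O(2^{(2h-1)i})$, as is each of its derivatives. Apply (\ref{dual}) in $x$ to the $z$-derivatives of $k_i$, and then in $y$ with $R=2^i$. The $i$th term is at most $C2^{(h-1)i}\|\eta\|_2\|\eta'\|_2$, and summing completes the proof.
\end{pf}

We pass from correlations to probabilities by a theorem of Chen, Dafnis and Paouris \cite[Theorem 1]{CDP}. Let $\eta_1,\dots,\eta_n$ be jointly Gaussian centred vectors with joint covariance matrix $\Sigma$, and let $\Sigma_0$ be its block diagonal part. The theorem states that, for non-negative $f_i$ and $p>0$, we have $\E\prod f_i(\eta_i)\le\prod\|f_i(\eta_i)\|_p$ if $\Sigma\le p\Sigma_0$, and that the reverse inequality holds if $\Sigma\ge p\Sigma_0$.

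\begin{prop}\label{hyp}
Let ${\cal G}_1,\dots,{\cal G}_n$ be linear spaces of jointly Gaussian centred variables, and let $\rho_{ik}$ be the supremum of the correlations between elements of ${\cal G}_i$ and ${\cal G}_k$. Suppose that $\sum_{k\ne i}\rho_{ik}\le\epsilon$ for each $i$. If $f_i\ge0$ is bounded and $\sigma({\cal G}_i)$-measurable, then
$$\prod_i\|f_i\|_{1-\epsilon}\le\E\prod_if_i\le\prod_i\|f_i\|_{1+\epsilon},$$
where for the left-hand inequality we assume $\epsilon<1$.
\end{prop}

\begin{pf}
For $\eta_i\in{\cal G}_i$ we have $|\mbox{var}\sum\eta_i-\sum\mbox{var}\,\eta_i|\le\epsilon\sum\mbox{var}\,\eta_i$. So the quoted theorem applies if each $f_i$ depends on finitely many variables. The general case follows by martingale convergence.
\end{pf}

For large $\ell$ we put
\begin{equation}
\epsilon_\ell=2C_0\sum_{k\ge1}2^{-\kappa k\ell},\qquad p=1+\epsilon_\ell,\qquad q=1-\epsilon_\ell, \label{pq}
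\end{equation}
so that $p,q\to1$ as $\ell\to\infty$. By Lemma \ref{corr}, Proposition \ref{hyp} applies with exponents $q$ and $p$ to the values of $X$ on any number of annuli centred at $0$, provided that consecutive annuli are separated by a factor of at least $2^\ell$.

\section{The entropy of a self-similar process}

Let $A_T=\{y:2^{-T}\le|y|\le1\}$. For $\nu\in\cS_h$ let $\nu^T$ and $\mu_h^T$ be the laws of the restriction $f|_{A_T}$ under $\nu$ and $\mu_h$. Put $D_T(\nu)=\int\log(d\nu^T/d\mu_h^T)\,d\nu^T$, with value $\infty$ if there is no density. We use two standard properties of relative entropy. First, $D_T(\nu)$ is the supremum of $\nu(F)$ over test functions $F$ that depend only on $f|_{A_T}$ and satisfy $\mu_h(2^F)\le1$. Second, for a finite partition $\{C_i\}$ determined by $f|_{A_T}$,
\begin{equation}
\sum_i\nu(C_i)\log\frac{\nu(C_i)}{\mu_h(C_i)}\le D_T(\nu). \label{part}
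\end{equation}
By self-similarity $A_T$ may be replaced by any dilate. The next proof follows the approach of Chiyonobu and Kusuoka \cite{CK} to hypermixing processes.

\begin{prop}\label{entropy}
For $\nu\in\cS_h$ the limit $I_h(\nu)=\lim_{T\to\infty}D_T(\nu)/T$ exists in $[0,\infty]$. It is convex in $\nu$ and vanishes at $\mu_h$, and
\begin{equation}
D_S(\nu)\le p(S+\ell)I_h(\nu)\quad(S>0). \label{sup}
\end{equation}
If $I_h(\nu)>\gamma$, there is a test function $F$ with
\begin{equation}
\nu(F)>\gamma\quad\mbox{and}\quad\sup_{T>0}\E\,2^{\int_0^TF(X_{0,s})\,ds}<\infty. \label{test}
\end{equation}
\end{prop}

\begin{pf}
Let $F_0$ be a test function depending on $f|_{A_S}$ with $\mu_h(2^{F_0})\le1$, and let $S'=S+\ell$. By Proposition \ref{hyp},
\begin{equation}
\E\,2^{p^{-1}\sum_{k=0}^{n-1}F_0(X_{0,v+kS'})}\le1\quad(v\in\R,\ n\ge1). \label{blocks}
\end{equation}
Taking $v=0$ gives $D_{nS'}(\nu)\ge n\nu(F_0)/p$. Since $D_T$ increases with $T$, it follows that $\liminf_TD_T(\nu)/T\ge D_S(\nu)/(pS')$. Letting $S\to\infty$ and then $\ell\to\infty$ shows that the limit exists, and (\ref{sup}) follows. Convexity is inherited from $D_T$.

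If $I_h(\nu)>\gamma$, choose $\ell$, $S$ and $F_0$ with $\nu(F_0)>\gamma pS'$, and put $F=F_0/(pS')$. Averaging (\ref{blocks}) over $v\in[0,S']$ and using Jensen's inequality bounds the expectation in (\ref{test}) by $1$ when $T=nS'$. As $F$ is bounded, this suffices.
\end{pf}

\section{Points with prescribed local form}

We first bound the set of points at which a law of large entropy is seen, even along a sequence of values of $T$. Let $E_\gamma$ be the set of $t\in\R^N$ such that, for some $h$, the measures $L^h_{t,T}$ have a limit point $\nu$ with $I_h(\nu)>\gamma$.

\begin{prop}\label{upper}
Almost surely $\dim E_\gamma\le N-\gamma$ for all $0\le\gamma<N$, and $E_N$ is empty.
\end{prop}

\begin{pf}
Since $E_\gamma$ is the union of the $E_{\gamma'}$ over rational $\gamma'>\gamma$, we may fix $\gamma\in[0,N]$. We may also restrict $t$ to a bounded set and the indices to an interval $(h_0,h_1)$.

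Take a pair $(h,\nu)$ with $I_h(\nu)>\gamma$. Let $F$ be as in (\ref{test}), and choose $\epsilon>0$ with $\nu(F)>\gamma+3\epsilon$. With $C_F$ and $K$ as in Lemma \ref{size}(b),(c), consider the neighbourhood
$$O=\{(h',\nu'):\nu'(F)>\gamma+3\epsilon,\ C_FK|h'-h|<\epsilon\}.$$
Suppose that $L^{h'}_{t,T}$ has a limit point $\nu'$ with $(h',\nu')\in O$. Let $z_n$ be the centre of a level $n$ cube containing $t$. Applying Lemma \ref{size}(c) for $s\le n-\sqrt n$, we find that for infinitely many $n$
$$\int_0^nF(X^h_{z_n,s})\,ds>(\gamma+\epsilon)n .$$
By (\ref{test}) and Markov's inequality, the expected number of level $n$ cubes whose centres satisfy this inequality is at most $C2^{(N-\gamma-\epsilon)n}$. So the set of such $t$ almost surely has zero $(N-\gamma)$-dimensional Hausdorff measure, and is empty if $\gamma=N$. By Lindel\"of's theorem, countably many sets $O$ cover all the pairs with $I_h(\nu)>\gamma$.
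\end{pf}

For the lower bound we show that every small cube contains many points at which the path imitates $\nu$ over a long range of scales.

\begin{lem}\label{many}
Let $\nu\in\cS_h$ with $I_h(\nu)<\gamma\le N$. Let $F=(F_1,\dots,F_r)$ be test functions bounded by $1$, and let $\epsilon>0$. Almost surely the following holds for all large $j$, with $n=\lceil\sqrt j\,\rceil$. Every level $j$ cube in $[-j,j]^N$ contains at least $2^{(N-\gamma)n}$ cubes of level $j+n$ whose centres $z$ satisfy
\begin{equation}
\Big|\frac1n\int_j^{j+n}F(X^h_{z,s})\,ds-\nu(F)\Big|_\infty\le\epsilon. \label{imit}
\end{equation}
\end{lem}

\begin{pf}
Choose $\gamma'\in(I_h(\nu),\gamma)$, and then $0<\delta<\epsilon/10$ with $(1-2\delta)(N-\gamma')>N-\gamma$. Choose $\ell$ so large that, in the notation (\ref{pq}),
\begin{equation}
I_h(\nu)<q\gamma'\quad\mbox{and}\quad 2N(q^{-1}-p^{-2})\le\kappa\delta/2. \label{choice}
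\end{equation}
We proceed in three steps.

(i) {\it An event that forces the averages.} Let $F$ depend only on values in $\{2^{-b}\le|y|\le2^b\}$. Partition $[-1,1]^r$ into $m_0$ cells of diameter at most $\delta$. For $S>0$ let $C_i$ be the set of $f$ for which $S^{-1}\int_0^SF(Z_sf)\,ds$ lies in the $i$th cell. This average has $\nu$-mean $\nu(F)$. By (\ref{part}),
$$\sum_i\nu(C_i)\log\frac1{\mu_h(C_i)}\le D_{S+2b}(\nu)+\log m_0 .$$
Put $S'=S+2b+\ell$. Fix $S$ so large that the right-hand side is less than $q\gamma'S'$ and $S>(1-\delta)S'$.

Take a periodic sequence $(i_k)$ of indices with $\nu(C_{i_k})>0$, and let $\rho S'$ be the mean over a period of $\log(1/\mu_h(C_{i_k}))$. We choose the frequencies of the indices within $\delta$ of $(\nu(C_i))_i$ in $\ell^1$, and close enough that $\rho<q\gamma'$. For an interval $J$ define
$$\Gamma(z,J)=\{X_{z,kS'}\in C_{i_k}\mbox{ whenever }[kS'-b,\,kS'+S+b]\subset J\}.$$
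This event depends only on the increments $X(z+y)-X(z)$ with $-\log|y|\in J$. By Proposition \ref{hyp} and periodicity,
\begin{equation}
c\,2^{-\rho|J|/q}\le\P(\Gamma(z,J))\le C\,2^{-\rho|J|/p}, \label{word}
\end{equation}
uniformly in $z$ and $J$. On $\Gamma(z,J)$ the average of $F(X_{z,s})$ over $s\in J$ is within $5\delta+O(1/|J|)$ of $\nu(F)$.

(ii) {\it A second moment estimate.} Let $a=\lfloor\delta n\rfloor$, $j'=j+2a$, $n'=n-2a$ and $J=[j',j+n]$. Fix a cube of level $j'$, and let $M$ be the number of its level $j+n$ subcubes whose centres $z$ satisfy $\Gamma(z,J)$. For large $j$ these centres satisfy (\ref{imit}), since the first $2a$ scales alter the average by at most $4\delta$. Also
\begin{equation}
\E M\ge c\,2^{(N-\rho/q)n'}\ge2\cdot2^{(N-\gamma)n}. \label{first}
\end{equation}
Let $z,z'$ be two centres with $|z-z'|=2^{-k}$. The event $\Gamma(z,J)\cap\Gamma(z',J)$ is contained in
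$$\Gamma(z,[j',k-\ell-1])\cap\Gamma(z,J\cap[k+\ell+1,\infty))\cap\Gamma(z',J\cap[k+\ell+1,\infty)),$$
where an empty interval imposes no condition. Lemma \ref{corr}, with origin at $z$, applies to each pair of the three families of increments involved. By Proposition \ref{hyp} and (\ref{word}), the probability is at most $C2^{-\rho(2n'-i)/p^2}$, where $i=\lfloor k\rfloor-j'$. There are at most $C2^{N(2n'-i)}$ pairs with a given $i$, and $i\ge-C$. Since $\rho<N$, summing over $i$ and adding the diagonal terms gives $\E M^2\le C2^{2n'(N-\rho/p^2)}$. By the Paley--Zygmund inequality, (\ref{first}) and (\ref{choice}),
\begin{equation}
\P(M\ge2^{(N-\gamma)n})\ge c\,2^{-\kappa\delta n/2}. \label{pz}
\end{equation}

(iii) {\it Many trials.} In a level $j$ cube choose $\lfloor2^{\kappa a}\rfloor$ cubes of level $j'$ with centres at least $2^{-j-a}$ apart. The count $M$ for each of them depends on increments within distance $C2^{-j-2a}$ of its centre. By Lemma \ref{corr}, correlations between these families of increments are at most $C2^{-\kappa a}$. Hence the right-hand inequality of Proposition \ref{hyp} applies with a bounded exponent. By (\ref{pz}), the probability that all the counts are less than $2^{(N-\gamma)n}$ is at most $\exp(-c\,2^{\kappa\delta n/2})$. As $n\ge\sqrt j$, this is summable over all $j$ and all level $j$ cubes in $[-j,j]^N$. The Borel--Cantelli lemma completes the proof.
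\end{pf}

Since the lemma applies to every cube, the rest of the construction is deterministic. This allows us to treat all local forms simultaneously.

\begin{theo}\label{lower}
Almost surely the following holds. Let $U\subset\R^N$ be non-empty and open, and let $0\le\gamma\le N$. Let $u\mapsto(h(u),\nu_u)$ be a continuous map from $U$ to $(0,1)\times\cal P$ such that $\nu_u\in\cS_{h(u)}$ and $I_{h(u)}(\nu_u)\le\gamma$ for all $u$. Then
$$\{u\in U:L^{h(u)}_{u,T}\to\nu_u\}$$
is non-empty and has dimension at least $N-\gamma$.
\end{theo}

\begin{pf}
It is enough to treat a fixed rational $\gamma\in(0,N]$. Choose a sequence of pairs, which we call {\it targets}, dense in $\{(h,\nu):\nu\in\cS_h,\ I_h(\nu)<\gamma\}$. By convexity $I_h((1-\epsilon)\nu+\epsilon\mu_h)\le(1-\epsilon)I_h(\nu)$, so the closure of the set of targets contains every pair with $I_h(\nu)\le\gamma$. Let $F_1,F_2,\dots$ be test functions bounded by $1$ that separate $\cal P$.

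Let $k(j)$ be the largest $k\le j$ such that the conclusion of Lemma \ref{many} holds at level $j$ for each of the first $k$ targets, with $F=(F_1,\dots,F_k)$ and $\epsilon=1/k$. Almost surely $k(j)\to\infty$. We work on this event and on that of Lemma \ref{size}(b) for all rational $h_0,h_1$.

Start with a cube in $U$ of large level $j_0$, and put $j_{l+1}=j_l+\lceil\sqrt{j_l}\,\rceil$. Suppose a cube of level $j_l$ with centre $z$ has been selected. Among the first $k(j_l)$ targets take one nearest to $(h(z),\nu_z)$, in a fixed metric, and select the subcubes of level $j_{l+1}$ that Lemma \ref{many} provides for it. This defines a non-empty compact limit set $\Lambda$. Dividing mass equally at each step gives each selected cube of level $j_l$ mass at most $C2^{-(N-\gamma)j_l}$. Since $j_{l+1}/j_l\to1$, the mass distribution principle gives $\dim\Lambda\ge N-\gamma$.

Let $u\in\Lambda$. Let $z_l$ be the centres of a nested sequence of selected cubes containing $u$, and let $(h^l,\nu^l)$ be their targets. By continuity and density, $(h^l,\nu^l)\to(h(u),\nu_u)$. For $j_l\le s<j_{l+1}$ put $f_s=X^{h^l}_{z_{l+1},s}$. By (\ref{imit}), $T^{-1}\int_{j_0}^TF_i(f_s)\,ds\to\nu_u(F_i)$ for every $i$.

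The quantity $2^s|u-z_{l+1}|$ tends to $0$ outside a set of $s$ of density zero. So Lemma \ref{size}(b),(c) allows us to replace $f_s$ by $X^{h(u)}_{u,s}$ in these averages. The measures $L^{h(u)}_{u,T}$ stay in a compact set, and therefore converge to $\nu_u$.
\end{pf}

\section{Fractional and multifractional Brownian motion}

We can now prove (\ref{main}).

\begin{theo}\label{fbm} (Fractional Brownian motion)
Almost surely the following holds for all $h\in(0,1)$, all $\nu\in\cS_h$ and all non-empty open $U\subset\R^N$. The set of points of $U$ at which $X(\cdot,h)$ has pathwise local form $\nu$ is non-empty if and only if $I_h(\nu)\le N$, and in that case it has dimension $N-I_h(\nu)$.
\end{theo}

\begin{pf}
The set is contained in $E_\gamma$ for every $\gamma<I_h(\nu)$. Apply Proposition \ref{upper}, and Theorem \ref{lower} with a constant map.
\end{pf}

As in \cite{FL}, local properties of the field pass to the diagonal process.

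\begin{theo} (Multifractional Brownian motion)
Let $h:\R^N\to(0,1)$ be locally $\eta$-H\"older, where $h(u)<\eta\le1$ for all $u$, and let $Y(t)=X(t,h(t))$. Take pathwise local forms at $u$ with index $h(u)$. Almost surely the following hold.

$(a)$ If $Y$ has pathwise local form $\nu$ at any point $u$, then $I_{h(u)}(\nu)\le N$.

$(b)$ Let $U$ be any open set, and let $\nu_u\in\cS_{h(u)}$ be any family such that $\nu_u$ and $I_{h(u)}(\nu_u)$ are continuous in $u\in U$. Then
$$\dim\{u\in U:Y\mbox{ has pathwise local form $\nu_u$ at }u\}=N-\inf_{u\in U}I_{h(u)}(\nu_u),$$
provided the right-hand side is positive.
\end{theo}

\begin{pf}
Since $\partial_hX$ is locally bounded, for every $u$
$$2^{h(u)s}\big(Y(u+2^{-s}y)-Y(u)\big)-X^{h(u)}_{u,s}(y)=O(2^{(h(u)-\eta)s}),$$
locally uniformly in $y$. So $Y$ and $X(\cdot,h(u))$ have the same pathwise local form at $u$ if either has one. Proposition \ref{upper} gives (a) and the upper bound in (b). For the lower bound apply Theorem \ref{lower} to the open sets $\{u\in U:I_{h(u)}(\nu_u)<\gamma\}$.
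\end{pf}

Stationarity of increments is the rule for local forms at typical points \cite{Fa}. It fails for every exceptional pathwise local form.

\begin{cor}
Almost surely, $\mu_h$ is the only law with stationary increments that is a pathwise local form of $X(\cdot,h)$ at any point.
\end{cor}

\begin{pf}
Such a law $\nu$ has $I_h(\nu)<\infty$, so by (\ref{sup}) it is absolutely continuous with respect to $\mu_h$ on $A_1$. Fix an interior point $y$ of $A_1$. The flow $Z_s$ is mixing under $\mu_h$ by Section 3, so $\mu_h$-almost every $f$ has pathwise local form $\mu_h$ at $y$. Hence so does $\nu$-almost every $f$, and by stationarity of increments the same is true at $0$. Integrating the averages at $0$ with respect to the invariant measure $\nu$ gives $\nu=\mu_h$.
\end{pf}

For an explicit example take Brownian motion, so $N=d=1$ and $h=1/2$. Let $\nu$ be the law of a Bessel process $R$ of dimension $\delta>2$ on the right of $0$ and an independent Brownian motion on the left. The drift of $R$ is $(\delta-1)/(2R)$, and $\E R(y)^{-2}=1/((\delta-2)y)$. Girsanov's theorem gives
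$$I_{1/2}(\nu)=\frac{(\delta-1)^2}{8(\delta-2)}.$$
So this local form occurs on the Brownian path exactly when $|\delta-5|\le2\sqrt2$. The dimension is greatest, and equal to $1/2$, when $\delta=3$.

\section{Sums of independent layers}

The construction of Section 5 leaves some scales uncontrolled. Here we develop the tools needed to control all of them. From now on $h$ is fixed.

Let $\psi\ne0$ be smooth, radial and supported in $B(0,1/2)$. Let $W_j$, $j\in\Z$, be independent $\R^d$-valued white noises on $\R^N\times[0,1]$, and put
$$G_j(x)=\iint2^{-hs}\psi(2^sx-z)\,W_j(dz,ds).$$
The {\it layers} $G_j$ are independent, identically distributed, smooth stationary Gaussian fields. The restrictions of $G_j$ to sets at mutual distances greater than $1$ are independent. Write $\langle g\rangle=|g|+|\nabla g|$. The supremum of $\langle G_j\rangle$ over a unit cube has Gaussian tails, so there is an almost surely finite random variable $C'$ with
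\begin{equation}
\langle G_j\rangle(x)\le C'\big(1+|j|+\log(1+|x|)\big)\quad(j\in\Z,\ x\in\R^N). \label{growth}
\end{equation}
The series
$$X(t)=\sum_{j\in\Z}2^{-hj}\big(G_j(2^jt)-G_j(0)\big)$$
therefore converges locally uniformly. It is Gaussian with stationary increments, and each coordinate has variance $\int_\R2^{-2hs}\|\psi(2^st+\cdot)-\psi\|_2^2\,ds$, which is a multiple of $|t|^{2h}$. After normalising $\psi$ it is an fBm. Our conclusions concern only the path, so we may work with this version.

Let $\cB$ be the closure of the smooth compactly supported functions in the norm $\|g\|=\sup_x(1+|x|)^{-h/2}\langle g\rangle(x)$. This is a separable Banach space on which translations act continuously. Almost surely $G_j\in\cB$, and $\E\,2^{\|G_j\|}<\infty$. Let $\cX$ be the Banach space of two-sided sequences ${\bf g}=(g_i)$ in $\cB$ with
$$|{\bf g}|=\sum_i\omega^{|i|}\|g_i\|<\infty,\qquad\mbox{where }\omega=2^{-\kappa/2},$$
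and let $(\tau{\bf g})_i=g_{i+1}$. Define $\pi{\bf g}(y)=\sum_i2^{-hi}(g_i(2^iy)-g_i(0))$. Using $|g_i|$ for $i\ge0$ and $|\nabla g_i|$ for $i<0$, we get
\begin{equation}
\sup_{|y|\le1}|\pi{\bf g}(y)|\le C|{\bf g}|. \label{pi}
\end{equation}
The layers seen from $t$ are $G^t_j=G_j(2^jt+\cdot)$. By (\ref{growth}) the sequence ${\bf G}^t=(G^t_j)$ lies in $\cX$ for every $t$, and
\begin{equation}
X_{t,j}=\pi(\tau^j{\bf G}^t). \label{code}
\end{equation}
For fixed $t$ it has the law of ${\bf G}=(G_j)$.

Elements of $\cB^n$ are called {\it words}. A {\it concatenation} from $\cW\subset\cB^n$ is a sequence $\bf w$ with $(w_{ln+1},\dots,w_{ln+n})\in\cW$ for all $l\in\Z$. The first lemma replaces a constraint by a set of words that can be joined freely, at almost no cost in probability. It uses a shadowing argument of the kind familiar in hyperbolic dynamics.

\begin{lem}\label{words}
Let $\phi:\cX\to\R$ be Lipschitz, $\lambda<\lambda'$ and $0<\gamma<N$. Suppose that
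\begin{equation}
\limsup_{T\to\infty}\frac1T\log\P\big(\phi(\tau^j{\bf G})\le\lambda\mbox{ for }0\le j<T\big)>-\gamma. \label{rate}
\end{equation}
Then there are $n\ge1$ and a compact $\cW\subset\cB^n$ with
\begin{equation}
\P((G_1,\dots,G_n)\in\cW)>2^{-\gamma n}, \label{big}
\end{equation}
such that $\phi(\tau^j{\bf w})\le\lambda'$ for every concatenation $\bf w$ from $\cW$ and every $j$.
\end{lem}

\begin{pf}
Choose $\delta>0$ so that the left-hand side of (\ref{rate}) exceeds $-(1-\delta)\gamma$, and let $\epsilon>0$.

(i) We find finitely many {\it types} ${\bf a}_1,\dots,{\bf a}_M\in\cX$ with the following property. Call $j$ {\it regular} if $|\tau^j{\bf G}-{\bf a}_i|<\epsilon$ for some $i$, and give $j$ the first such type. Then, for large $T$, at least $(1-\delta)T$ of the integers $j\in[0,T)$ are regular, outside an event of probability $2^{1-NT}$.

Put $\eta_k=\sum_{|i|>k}\omega^{|i|}$. We have
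$$\sum_{0\le j<T}\ \sum_{|i|>k}\omega^{|i|}\|G_{j+i}\|=\eta_k\sum_ic_i\|G_i\|,$$
where $0\le c_i\le1$ and $\sum c_i=T$. By independence and Jensen's inequality, $\E\,2^{\sum c_i\|G_i\|}\le(\E\,2^{\|G_0\|})^T$. So $\sum c_i\|G_i\|\le KT$ outside an event of probability $2^{-NT}$, with $K$ independent of $k$. Fix $k$ with $4K\eta_k\le\delta\epsilon$. Then the inner sum is at least $\epsilon/2$ for at most $\delta T/2$ values of $j$.

Next take a compact ${\cal K}\subset\cB$. The probability that more than $\delta T/(4k+2)$ of the $G_i$ with $-k\le i<T+k$ lie outside $\cal K$ is at most $2^{T+2k}\P(G_0\notin{\cal K})^{\delta T/(4k+2)}$. If $\cal K$ is large enough, this is at most $2^{-NT}$ for large $T$. The sequences with entries in $\cal K$ for $|i|\le k$, and zero otherwise, form a compact subset of $\cX$. A finite $\epsilon/2$-net of this set provides the types.

(ii) For a type $\bf a$ let $\cW({\bf a},n)$ be the set of words $(g_1,\dots,g_n)$ that extend to some ${\bf g}\in\cX$ with
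\begin{equation}
|{\bf g}-{\bf a}|<\epsilon,\qquad|\tau^n{\bf g}-{\bf a}|<\epsilon,\qquad\phi(\tau^j{\bf g})<\lambda+\epsilon\quad(0\le j<n). \label{loop}
\end{equation}
These sets are open. We claim that one of them satisfies (\ref{big}).

Suppose that the event in (\ref{rate}) occurs and the exceptional event of (i) does not. Let $s_1$ be the first regular integer in $[0,T)$ and $t_1$ the last one of the same type. Let $s_2$ be the first regular integer after $t_1$ and $t_2$ the last one of its type, and so on. This stops after at most $M$ steps. The intervals $[s_i,t_i]$ contain all the regular integers, so $\sum(t_i-s_i)\ge(1-\delta)T-M$. When $t_i>s_i$, the word $(G_{s_i+1},\dots,G_{t_i})$ lies in $\cW({\bf a},t_i-s_i)$, where $\bf a$ is the type of $s_i$.

There are at most $(MT^2+1)^M$ choices of endpoints and types, and for each choice these words are independent. If the claim were false, the probability in (\ref{rate}) would be at most
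$$(MT^2+1)^M\,2^{-\gamma((1-\delta)T-M)}+2^{1-NT},$$
contrary to the choice of $\delta$. By inner regularity, some $\cW({\bf a},n)$ thus has a compact subset $\cW$ satisfying (\ref{big}).

(iii) Let $\bf w$ be a concatenation from $\cW$. Extend its $l$th word as in (\ref{loop}), and shift the extension to get a sequence ${\bf e}^l$ that agrees with $\bf w$ on $(ln,ln+n]$. The differences ${\bf d}^l={\bf e}^l-{\bf e}^{l-1}$ satisfy $|\tau^{ln}{\bf d}^l|<2\epsilon$. By telescoping,
$$w_i-e^0_i=\sum_{l\ge1}d^l_i\,{\bf 1}_{\{i>ln\}}-\sum_{l\le0}d^l_i\,{\bf 1}_{\{i\le ln\}} .$$
Hence for $0\le j<n$
$$|\tau^j({\bf w}-{\bf e}^0)|\le2\epsilon\sum_l\omega^{|ln-j|}\le\frac{4\epsilon}{1-\omega}.$$
The same estimate holds on every other block. So $\phi(\tau^j{\bf w})\le\lambda+C\epsilon$ for all $j$, where $C$ depends only on $\phi$ and $\omega$. It remains to choose $\epsilon$ small at the outset.
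\end{pf}

The second lemma finds points from which the layers look like a concatenation.

\begin{lem}\label{tree}
Let $0<\gamma<N$, let $\cW\subset\cB^n$ be a compact set satisfying $(\ref{big})$, and let $\epsilon>0$. Let $E$ be the set of $t$ for which there is a concatenation $\bf w$ from $\cW$ with $\|G^t_j-w_j\|\le3\epsilon$ for all large $j$. Almost surely $\dim(E\cap U)\ge N-\gamma$ for every non-empty open $U$.
\end{lem}

\begin{pf}
Fix $0<\zeta<N-\gamma$. The entries of the words of $\cW$ form a compact set. So we may fix $0<\rho\le1/4$ such that $\|g(\cdot+v)-g\|\le\epsilon$ for every such entry $g$ and all $|v|\le2\rho$. Let $m$ be a large multiple of $n$, and put $R=m^{4/h}$ and $r_l=2^{-lm}$.

(i) {\it A tree.} The root is any point, assigned to any generation $l_0\ge0$. The children of a node $z$ of generation $l$ are the points of $z+10Rr_{l+1}\Z^N$ within distance $\rho r_l$ of $z$. Their number is between $c(2^m/R)^N$ and $2^{mN}$. All descendants of $z$ lie within $2\rho r_l$ of $z$. Put $B_z=B(z,Rr_l)$.

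Call a child $z'$ of $z$ {\it open} if $(G^{z'}_{lm+1},\dots,G^{z'}_{lm+m})$ agrees on $B(0,R)$ with some element of $\cW^{m/n}$. This has probability at least $2^{-\gamma m}$. Call $z$ {\it clean} if
\begin{equation}
\langle G_j\rangle(2^jx)\le m+j-lm\quad(j>lm,\ x\in B_z). \label{clean}
\end{equation}
For large $m$, the probability that $z$ is not clean is at most
$$\sum_{i\ge1}C(2^iR)^Ne^{-c(m+i)^2}\le2^{-mN}.$$
A {\it chain} is a line of descent from the root in which every node is clean and every node but the root is open. Let $\Lambda$ be the compact set of limits of infinite chains.

(ii) {\it We show that $\Lambda\subset E$.} Let $t$ be the limit of a chain $(z_l)$. The words witnessing openness define $w_j$ for $j>l_0m$, and we extend this to a concatenation. Let $lm<j\le(l+1)m$ with $l\ge l_0$, and put $v=2^j(t-z_{l+1})$, so $|v|\le2\rho$. Then $G^t_j=w_j(\cdot+v)$ on $B(0,R-1)$. By compactness, $\langle w_j\rangle(x+v)\le\epsilon(1+|x|)^{h/2}$ for $|x|\ge R-1$, if $m$ is large. It is therefore enough to prove that, for large $j$,
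\begin{equation}
\langle G^t_j\rangle(x)\le\epsilon(1+|x|)^{h/2}\quad(|x|\ge R-1). \label{far}
\end{equation}

If $t+2^{-j}x\notin B_{z_{l_0}}$ then $|x|\ge2^jr_{l_0}$, and (\ref{far}) follows from (\ref{growth}) for large $j$. Otherwise let $l'\le l$ be greatest with $t+2^{-j}x\in B_{z_{l'}}$. By (\ref{clean}), $\langle G^t_j\rangle(x)\le m(l-l'+2)$. If $l'<l$, maximality gives $|x|\ge(R-1)2^{(l-l'-1)m}$. Since $R^{h/2}=m^2$, in all cases $\langle G^t_j\rangle(x)\le Cm^{-1}(1+|x|)^{h/2}$. This gives (\ref{far}) if $m$ is large.

(iii) {\it Survival.} Following the percolation method of Lyons \cite{Ly}, we {\it retain} each node other than the root with probability $2^{-\zeta m}$, independently of everything else. Let $M$ be the number of open retained children of the root. Since $R$ is a power of $m$, we have $\E M\ge cR^{-N}2^{(N-\gamma-\zeta)m}\ge4$ for large $m$.

Let $q_k$ be the probability that there is a retained chain of $k$ steps. By stationarity and scaling it does not depend on the root or its generation. The chains of the subtree rooted at a child $z'$ depend only on the retention variables below $z'$ and on the functions $G_j(2^j\cdot)$, $j>(l_0+1)m$, restricted to $B_{z'}$. For different children these balls are at least $8Rr_{l_0+1}$ apart. So the subtrees are independent of each other, and of the set of open retained children. Allowing for the event that the root is not clean,
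$$q_{k+1}\ge\E\big(1-(1-q_k)^M\big)-2^{-mN}.$$
Clearly $q_0\ge2^{-mN}$. Suppose that $q_k\ge2^{-mN}$. Since $M\le2^{mN}$ we have $1-(1-q_k)^M\ge\frac12M2^{-mN}$, and so $q_{k+1}\ge2^{-mN}$. By induction and K\"onig's lemma, an infinite retained chain exists with probability at least $2^{-mN}$.

(iv) {\it Dimension.} A set of diameter $\Delta\in[r_{l+1},r_l)$, with $l\ge l_0$, contains limits of descendants of at most one node of generation $l$. The line of descent to that node is retained with probability $(r_l/r_{l_0})^\zeta\le C\Delta^\zeta$. Thus, given the layers, if $\Lambda$ has zero $\zeta$-dimensional Hausdorff measure then almost surely no infinite chain is retained. By (iii), $\P(\dim\Lambda\ge\zeta)\ge2^{-mN}$.

Any ball contains infinitely many roots, of increasing generations, for which the doubles of the balls $B_z$ are disjoint and contained in it. Their trees are independent, so almost surely one of them has $\dim\Lambda\ge\zeta$. Taking a countable base of balls and letting $\zeta$ increase to $N-\gamma$ completes the proof.
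\end{pf}

\section{Constraints at every scale}

We call $\Phi:\Omega\to\R$ a {\it constraint function} if, for some $b\ge0$,
$$|\Phi(f)-\Phi(f')|\le C\sup_{y\in A_b}|f(y)-f'(y)|\quad(f,f'\in\Omega).$$
Define the non-increasing function
$$\theta(\lambda)=\inf\{I_h(\nu):\nu\in\cS_h,\ \nu\{\Phi\le\lambda\}=1\},$$
with $\inf\emptyset=\infty$, and put $\theta(\lambda-)=\inf_{\lambda'<\lambda}\theta(\lambda')$. We first identify $\theta$ as a persistence exponent.

\begin{prop}\label{pers}
Let $P_T(\lambda)=\P(\Phi(X_{0,s})\le\lambda\mbox{ for }0\le s\le T)$. Then
$$\lim_{T\to\infty}\frac1T\log P_T(\lambda)=-\theta(\lambda).$$
\end{prop}

\begin{pf}
The event is determined by the path on $A_{T+b}$. If $\nu\in\cS_h$ is carried by $\{\Phi\le\lambda\}$, the event has $\nu$-probability $1$, by invariance and continuity in $s$. So (\ref{part}) gives $P_T(\lambda)\ge2^{-D_{T+b}(\nu)}$, which proves the lower bound.

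Let $0<\gamma<\theta(\lambda)$. By Lemma \ref{size}(a) there is $K$ with $\P(L_{0,T}\notin{\cal P}_K)\le2^{-\gamma T}$. The set $\cal C$ of measures in ${\cal P}_K$ carried by $\{\Phi\le\lambda\}$ is compact. By Proposition \ref{entropy}, the compact set ${\cal C}\cap\cS_h$ is covered by finitely many open sets $\{\nu:\nu(F_i)>\gamma\}$, where each $F_i$ satisfies the moment bound in (\ref{test}).

For all large $T$, every measure in $\cal C$ of the form $T^{-1}\int_0^T\delta_{Z_sf}\,ds$ lies in one of these open sets. Otherwise a sequence of exceptions would converge to a point of ${\cal C}\cap\cS_h$ outside their union. Hence
$$P_T(\lambda)\le2^{-\gamma T}+\sum_i\P(L_{0,T}(F_i)>\gamma)\le C2^{-\gamma T}.$$
\end{pf}

The next theorem contains (\ref{main2}). No convexity, symmetry or monotonicity of $\Phi$ is required.

\begin{theo}\label{hard}
Let $X$ be index-$h$ fBm from $\R^N$ to $\R^d$, let $\Phi$ be a constraint function, and put $\Phi^*(t)=\limsup_{s\to\infty}\Phi(X_{t,s})$. Almost surely the following hold for all $\lambda$ and all non-empty open $U$.

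$(a)$ The set $\{t:\Phi^*(t)\le\lambda\}$ is empty if $\theta(\lambda)>N$, and otherwise has dimension at most $N-\theta(\lambda)$.

$(b)$ If $\theta(\lambda-)<N$, then
$$\dim\{t\in U:\Phi^*(t)<\lambda\}=N-\theta(\lambda-).$$
\end{theo}

\begin{pf}
(a) Let $\Phi^*(t)\le\lambda$. By Lemma \ref{size}(b), $L_{t,T}$ has a limit point $\nu\in\cS_h$. It is carried by the closed set $\{\Phi\le\lambda+\epsilon\}$ for each $\epsilon>0$, so $I_h(\nu)\ge\theta(\lambda)$. Thus $t\in E_\gamma$ for all $\gamma<\theta(\lambda)$, and Proposition \ref{upper} applies.

(b) The upper bound follows from (a) on taking a union over rational $\lambda'<\lambda$. For the lower bound, take rationals $\lambda_1<\lambda_2<\lambda_3$ and $\gamma\in(\theta(\lambda_1),N)$. By (\ref{pi}), the function
$$\phi({\bf g})=\sup_{0\le s\le1}\Phi(Z_s\pi{\bf g})$$
is Lipschitz on $\cX$. By (\ref{code}) and Proposition \ref{pers} it satisfies (\ref{rate}) at level $\lambda_1$. Lemma \ref{words} provides a set $\cW$ whose concatenations satisfy $\phi(\tau^j{\bf w})\le\lambda_2$ for all $j$.

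Let $t$ be a point given by Lemma \ref{tree}, with concatenation $\bf w$. For any $j_0$, the entries of index at most $j_0$ contribute $O(\omega^j)$ to $|\tau^j({\bf G}^t-{\bf w})|$. Hence
$$\limsup_{j\to\infty}|\tau^j({\bf G}^t-{\bf w})|\le\frac{6\epsilon}{1-\omega}.$$
For small $\epsilon$, (\ref{code}) now gives $\Phi^*(t)\le\lambda_3$. So almost surely $\dim\{t\in U:\Phi^*(t)\le\lambda_3\}\ge N-\gamma$ for all $U$. This holds simultaneously for all such rationals, and (b) follows.
\end{pf}

For convex constraints the distinction between strict and weak inequalities disappears.

\begin{cor}\label{convex}
Let $\Phi$ be a convex constraint function. Suppose that $\Phi(f_0)<\lambda$ for some $f_0\in\Omega$ that is positively homogeneous of degree $h$ and smooth away from $0$. Then $\theta$ is finite and continuous at $\lambda$. Almost surely the set
$$\{t:\Phi(X_{t,s})\le\lambda\mbox{ for all large }s\}$$
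is empty if $\theta(\lambda)>N$, and has dimension $N-\theta(\lambda)$ in every non-empty open set if $\theta(\lambda)<N$.
\end{cor}

\begin{pf}
Gaussian measures are log-concave, so $\log P_T(\lambda)$ is concave in $\lambda$. By Proposition \ref{pers}, $\theta$ is convex. We show that it is finite on $(\Phi(f_0),\infty)$.

Let $\varphi=\chi_0f_0$, with $\chi_0$ as in Lemma \ref{corr}, and for integer $T$ let $f_T(y)=\sum_{i=0}^T2^{-hi}\varphi(2^iy)$. Then $f_T=f_0$ on $A_T$. Put $\Psi(\xi)=|\xi|^{h+N}\widehat\varphi(\xi)$. The squared Cameron--Martin norm of $f_T$ is a constant multiple of
$$\int\Big|\sum_{i=0}^T\Psi(2^{-i}\xi)\Big|^2|\xi|^{-N}d\xi .$$
This is $O(T)$, since $\sum_{i\in\Z}|\Psi(2^{-i}\xi)|$ is bounded and $\int|\Psi(\xi)||\xi|^{-N}d\xi<\infty$. The Cameron--Martin formula and then the Gaussian correlation inequality \cite{Ro} give
$$\P\big(|X(y)-f_0(y)|\le\epsilon|y|^h\mbox{ on }A_T\big)\ge2^{-CT}\,\P\big(|X(y)|\le\epsilon|y|^h\mbox{ on }A_1\big)^T .$$
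The last probability is positive, so $\theta(\Phi(f_0)+C\epsilon)<\infty$ for every $\epsilon>0$.

Thus $\theta$ is continuous at $\lambda$. The set in question lies between $\{\Phi^*<\lambda\}$ and $\{\Phi^*\le\lambda\}$, so Theorem \ref{hard} applies.
\end{pf}

\section{Points of increase and other examples}

Let $N=d=1$. Recall that $t$ is a {\it point of increase} of $X$ if $X(t-y)\le X(t)\le X(t+y)$ for all sufficiently small $y>0$.

\begin{theo} (Points of increase)
Let $X$ be real index-$h$ fBm on $\R$.

$(a)$ If $h\le1/2$, then almost surely $X$ has no points of increase.

$(b)$ If $h>1/2$, then almost surely the points of increase in each non-empty open interval form a set of dimension $1-\theta_h\ge2h-1$, where
$$\theta_h=-\lim_{T\to\infty}\frac1T\log\P\big(X(-y)\le0\le X(y)\mbox{ for }2^{-T}\le y\le1\big).$$
\end{theo}

\begin{pf}
Apply Corollary \ref{convex} with $\Phi(f)=\max\{f(-1),-f(1)\}$, $\lambda=0$ and $f_0(y)=\mbox{sign}(y)|y|^h$. The set in the corollary is the set of points of increase, and $\theta(0)=\theta_h$.

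Molchan's theorem \cite{Mol}, in the equivalent form for the stationary Lamperti transform (see \cite{LS}), states that
$$\P\big(X(y)\ge0\mbox{ for }2^{-T}\le y\le1\big)=2^{-(1-h)T+o(T)}.$$
The processes $X(y)$ and $-X(-y)$, $y\ge0$, are both fBm, and their cross-covariance is
$$\E\big(-X(y)X(-y')\big)=\tfrac12\big((y+y')^{2h}-y^{2h}-y'^{2h}\big).$$
This is non-negative if $h>1/2$ and non-positive if $h<1/2$. Comparing with two independent copies, Slepian's inequality gives $\theta_h\le2(1-h)<1$ in the first case and $\theta_h\ge2(1-h)>1$ in the second. The remaining case $h=1/2$ is the theorem of \cite{DEK}.
\end{pf}

Other classical sets are obtained by changing $\Phi$. Taking $\Phi(f)=f(-1)$ gives $\theta(0)=1-h$, so the local record times have dimension $h$, in agreement with \cite{BCSW}. Taking $\Phi(f)=\sup_{|y|=1}|f(y)|$ and $f_0=0$ gives the dimension of the slow points for all $N$ and $d$; compare \cite{Da,KL,Pe}.

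For cone points let $N=1$, and let $K\ne\R^d$ be a closed convex cone with an interior point $v$. Let $\Phi(f)$ be the greater of the signed distances from $f(1)$ and $f(-1)$ to $K$, and let $f_0(y)=|y|^hv$. Consider the times $t$ near which the path stays in $X(t)+K$. They form a set of dimension $1-\theta(0)$ if $\theta(0)<1$, and there are none if $\theta(0)>1$. This extends the relation between Brownian cone points and exit exponents \cite{Ev} to every index $h$.

\section{Further work}

Theorem \ref{fbm} settles the critical case $I_h(\nu)=N$, but Theorem \ref{hard} does not say whether points exist when $\theta(\lambda)=N$. For the sets in Corollary \ref{convex} the exponent alone cannot decide this. Brownian motion has local maxima but no points of increase, and both have exponent $1$. We have not computed $\theta_h$, and we have treated constraints at every scale only for a constant index.

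All our results are for Gaussian processes. The entropy (\ref{ent}) also makes sense relative to the stable motions that are the local forms of the multistable processes of \cite{FL}. There a single large jump can dominate many scales and Lemma \ref{size}(a) fails, so a full description would have to allow mass to escape to infinity.

\end{document}
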